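\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Collisional Evolution of Fermionic Mixed States:\\
Quantum Boltzmann Equations for Lattice Gases\\ at All Kinetic Times}
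\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider fermions on $\bZ^d$, $d=2,3$, with finitely many velocities. They
evolve under a local, translation invariant unitary map in which free streaming
alternates with weak on-site collisions. We prove that slowly varying quasi-free
mixed states remain locally quasi-free, and that their density follows a
nonlinear, spatially inhomogeneous Uehling--Uhlenbeck system. The result holds on
every bounded interval of kinetic time, arbitrarily far from equilibrium, and
with the optimal rate. The dynamics contains no noise, measurement or disorder.
The theorem applies directly to the fermionic Broadwell gas. With a fixed number
of auxiliary modes per site, it yields every discrete velocity model whose binary
collisions conserve momentum and energy.
\end{abstract}

\section{Introduction}

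The equation that describes a large system of fermions depends on the time scale
on which the system is observed. The best understood case is the mean-field
regime, where $N$ particles evolve according to
\[
i\eps\partial_t\psi_t=\Big[\sum_{j=1}^N-\eps^2\Delta_{x_j}
+\frac1N\sum_{i<j}V(x_i-x_j)\Big]\psi_t,\qquad \eps=N^{-1/3}.
\]
For times of order one, a quasi-free state with a semiclassical structure stays
close to a quasi-free state. Its one-particle density solves the Hartree--Fock
equation
\begin{equation}\label{eq:HF}
i\eps\partial_t\gamma_t=[h_{\rm HF}(\gamma_t),\gamma_t].
\end{equation}
This was shown for Slater determinants in \cite{EESY,BPS}. For mixed states it is
due to Benedikter, Jak\v{s}i\'c, Porta, Saffirio and Schlein \cite{BJPSS}, whose
work is our starting point. Singular potentials were later considered in
\cite{PRSS,CLS}, and extended gases in \cite{FPS}.

\medskip

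Equation (\ref{eq:HF}) preserves the spectrum of $\gamma_t$, and hence the
entropy. It cannot describe the return to equilibrium, which takes place on a
longer time scale and is caused by collisions. On that scale the state is still
expected to obey Wick's rule locally. Its phase-space density $f(\tau,\xi,v)$,
however, should solve the quantum Boltzmann equation of Nordheim, Uehling and
Uhlenbeck \cite{No,UU},
\begin{equation}\label{eq:UU}
(\partial_\tau+v\cdot\nabla_\xi)f=\int dv_*\,d\sigma\,B\,
\big[f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)\big].
\end{equation}
Here $B$ is the collision kernel and primes refer to the velocities after the
collision.

\medskip

The derivation of (\ref{eq:UU}) in the weak coupling limit has been studied since
\cite{Hu}. In \cite{ESY} the equation is obtained under the assumption that a
restricted form of Wick's rule propagates. Perturbation series are analyzed term
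by term in \cite{BCEP,LS}, and a conditional derivation is given in \cite{CH}.
Collision terms appear in \cite{CC} as corrections to the dynamics near the Fermi
ball. Recently, the kinetic time scale was reached in \cite{MNST} for the
two-point time correlation function near equilibrium. Much more is known for
classical systems. Lanford's theorem \cite{La} has been extended to arbitrary
kinetic times in \cite{DHM}, and the wave kinetic equation has been derived for
short and for long times in \cite{DH1,DH2}. These proofs discard a small set of
bad initial data and argue pathwise on the rest. This step has no direct
counterpart for non-commuting fields.

\medskip

In the present paper we study the problem for lattice gases. The particles live
on $\bZ^d$ and have finitely many velocities $v_j\in\bZ^d$. One time step is the
unitary map
\begin{equation}\label{eq:U}
\exp\Big(-i\sum_{x}\big(N^{-1/2}V_x+N^{-1}W_x\big)\Big)\,e^{-iH_0},
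\end{equation}
where $e^{-iH_0}$ translates each particle by its velocity and $V_x,W_x$ act at
the site $x$. Equivalently, this is a periodically kicked Fermi gas with linear
bands. Lengths and times are measured in units of $N$, so a particle meets about
$N$ others per unit time. The term $W$ therefore carries the usual mean-field
coupling. The collision term $V$ has zero expectation, is larger by a factor
$\sqrt N$, and acts at second order. A Gronwall estimate that sees only the size
of $V$ loses a factor $\exp(c\sqrt N)$.

\medskip

The basic example has $d=2$, velocities $v_{1,2}=\pm e_1$ and $v_{3,4}=\pm e_2$,
and
\begin{equation}\label{eq:V}
V=a_1^*a_2^*a_3a_4+a_4^*a_3^*a_2a_1 .
\end{equation}
If $N^{-1/2}$ is replaced by $\pi/2$, then (\ref{eq:U}) acts on occupation numbers
as the automaton of Hardy, Pomeau and de Pazzis \cite{HPP}. For large $N$, the
analog of (\ref{eq:UU}) is the Broadwell system \cite{Br} with Pauli blocking,
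\begin{equation}\label{eq:Broadwell}
\begin{split}
&(\partial_\tau\pm\partial_{\xi_1})f_{1,2}=Q,\qquad
(\partial_\tau\pm\partial_{\xi_2})f_{3,4}=-Q,\\
&Q=f_3f_4(1-f_1)(1-f_2)-f_1f_2(1-f_3)(1-f_4).
\end{split}
\end{equation}
It is not obvious that such a limit should hold. For deterministic classical
particles with four velocities, recollisions survive in the Boltzmann--Grad limit
and the Broadwell equation fails \cite{Uc}. It has been derived from a stochastic
dynamics in \cite{CDPP}. In the quantum lattice gas of \cite{Ye}, a Boltzmann
equation is enforced by measuring the system after every step.

\medskip

Our main result is that the unitary dynamics (\ref{eq:U}) by itself produces the
kinetic equation, with an error of order $N^{-1/2}$, on every bounded interval of
macroscopic time. To our knowledge, this is the first derivation of a nonlinear
quantum Boltzmann equation, for arbitrary kinetic times and in a fixed dimension,
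from a local dynamics without noise. We do not derive (\ref{eq:UU}) itself.
Discrete time and linear bands are essential to our proof, and a time-independent
Hamiltonian with a curved dispersion relation is beyond its reach.

\section{Lattice gas dynamics, quasi-free states and main result}

{\it Observables.} Let $d\in\{2,3\}$. We fix a finite set of species $j$, with
velocities $v_j\in\bZ^d$, and a number $m$ of internal states. The observables
form the CAR algebra generated by the annihilation operators $a_{x,j,\sigma}$,
where $x\in\bZ^d$ and $1\le\sigma\le m$. A pair $(x,j)$ is called a {\it cell}.
The operators of one cell generate a copy of the CAR algebra $\mathfrak M$ over
$\mathbb C^m$.

\medskip

{\it Mixed states.} A state is even if it vanishes on monomials of odd degree.
Given an even state $\rho_{x,j}$ on $\mathfrak M$ for each cell, there is a unique
state $\bigotimes\rho_{x,j}$ which has these marginals and factorizes over
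distinct cells \cite{AM}. If $m=1$, an even state on $\mathfrak M$ is determined
by the number $f=\rho(a^*a)\in[0,1]$. The product is then the quasi-free state
whose one-particle density is the multiplication operator by $f_{x,j}$.

\medskip

{\it Collision rules.} Let $\cR$ be a finite, non-empty set of rules. A rule $I$
involves four species, and we write $j\in I$ for these. Their velocities are
required to be distinct, with no three on a line. The rule is specified by two
even self-adjoint operators $V_I,W_I$ in the algebra of the four corresponding
cells at one site. We impose the following selection rule.
\begin{itemize}
\item[(A)] For each $I\in\cR$ and $j\in I$ there is an automorphism $\theta_{j,I}$
of $\mathfrak M$ which changes the sign of some of the $a_\sigma$ and fixes the
others. Acting on species $j$, it maps $V_I$ to $-V_I$. It leaves invariant all
$V_{I'}$ with $I'\ne I$, and all $W_{I'}$.
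\end{itemize}
For the single rule (\ref{eq:V}), (A) holds with the parity $a_j\mapsto-a_j$. The
operator $W$ can then be any real function of the occupation numbers.

\medskip

{\it Time evolution of mixed states.} Let $N\ge1$ and $\lambda=N^{-1/2}$. Denote
by $\mathsf S$ the automorphism $a_{x,j,\sigma}\mapsto a_{x-v_j,j,\sigma}$. Denote
by $G_I$ the product over $x\in\bZ^d$ of the commuting automorphisms
\[
A\mapsto e^{i(\lambda V_{I,x}+\lambda^2W_{I,x})}\,A\,
e^{-i(\lambda V_{I,x}+\lambda^2W_{I,x})} .
\]
We enumerate the rules as $I_1,\dots,I_{|\cR|}$. An initial state $\omega_N$
evolves into
\begin{equation}\label{eq:evol}
\omega_{N,t}=\omega_N\circ\big(\mathsf S\,G_{I_1}\cdots G_{I_{|\cR|}}\big)^t,
\qquad t=0,1,2,\dots
\end{equation}

{\it The kinetic equation.} Put
$\cL_I=i[W_I,\cdot\,]-\frac12[V_I,[V_I,\cdot\,]]$. For a family $\rho=(\rho_j)$ of
even states and $B\in\mathfrak M$, let
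\[
\cQ_j(\rho)(B)=\sum_{I\ni j}\Big(\bigotimes_{i\in I}\rho_i\Big)(\cL_IB_j),
\]
where $B_j$ is the copy of $B$ in species $j$. The first part of $\cL_I$ gives a
self-consistent Hartree term, and the second gives the collision term. The
limiting equation is
\begin{equation}\label{eq:kin}
(\partial_\tau+v_j\cdot\nabla_\xi)\rho_j=\cQ_j(\rho),\qquad
\rho_j(0,\xi)=\rho_j^0(\xi),\qquad \xi\in\bR^d .
\end{equation}
If the $\rho_j^0$ are Lipschitz functions with values in the even states, then
(\ref{eq:kin}), integrated along characteristics, has a unique global solution
with values in the even states. This is shown in Appendix \ref{app:kin}.

\medskip

{\it Main result.} Our first theorem identifies the state of any fixed number of
cells, wherever they are located.

\begin{thm}\label{thm:main}
Assume (A). For each $j$, let $\rho_j^0$ be a Lipschitz function on $\bR^d$ whose
values are even states on $\mathfrak M$, invariant under all $\theta_{j,I}$. Let
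$\omega_{N,t}$ be the evolution (\ref{eq:evol}) of
$\omega_N=\bigotimes_{x,j}\rho_j^0(x/N)$, and let $\rho$ solve (\ref{eq:kin}).

Then, for every $\tau_*>0$ and $p\in\mathbb N$, there is a constant $K$ such that
\begin{equation}\label{eq:main}
\Big|\,\omega_{N,t}(A)-\Big(\bigotimes_{x,j}\rho_j(t/N,x/N)\Big)(A)\Big|
\le KN^{-1/2}\|A\|
\end{equation}
for all $N\ge1$, all $0\le t\le\tau_*N$, and all $A$ in the algebra generated by
any $p$ cells.
\end{thm}

We now specialize to the discrete forms of (\ref{eq:UU}). Suppose that each rule
is a reaction $I=(j_1,j_2\,|\,j_3,j_4)$ with a rate $q_I\ge0$. Set
$\epsilon_{j,I}=1$ for $j=j_1,j_2$, set $\epsilon_{j,I}=-1$ for $j=j_3,j_4$, and
set $\epsilon_{j,I}=0$ otherwise. The corresponding Uehling--Uhlenbeck system is
\begin{equation}\label{eq:DVM}
(\partial_\tau+v_j\cdot\nabla_\xi)f_j=\sum_{I\in\cR}\epsilon_{j,I}\,q_I
\big[f_{j_3}f_{j_4}(1-f_{j_1})(1-f_{j_2})
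-f_{j_1}f_{j_2}(1-f_{j_3})(1-f_{j_4})\big].
\end{equation}
A non-trivial reaction that conserves momentum and kinetic energy has its
velocities at the corners of a rectangle, so it is an admissible rule. We take
$W_I=0$ and
\begin{equation}\label{eq:VI}
V_I=\sqrt{q_I}\;M_I\,\big(a_{j_1}^*a_{j_2}^*a_{j_3}a_{j_4}+\text{h.c.}\big).
\end{equation}
If there is only one rule, we take $m=1$ and $M_I=1$. If there are several, each
cell contains, besides the physical mode $a_j$, one auxiliary mode $c_{j,I}$ for
every rule, and
\[
M_I=\prod_{j\in I}(c_{j,I}+c_{j,I}^*).
\]
Thus a collision of type $I$ switches one bit on each of the four cells involved.
These bits travel with the cells and are never reset.

\begin{thm}\label{thm:UU}
Consider the lattice gas (\ref{eq:VI}), and let $f_j^0:\bR^d\to[0,1]$ be
Lipschitz. Let the physical modes start in the quasi-free state with one-particle
density $f_j^0(x/N)$, and let the auxiliary modes, if any, start empty. Let $f$
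solve (\ref{eq:DVM}) with initial data $f^0$. For a cell ${\bf x}=(x,j)$, write
$f_t({\bf x})=f_j(t/N,x/N)$.

Then, for every $\tau_*>0$ and $k\in\mathbb N$, there is a constant $K$ such that
\[
\Big|\,\omega_{N,t}\big(a^*_{{\bf y}_1}\cdots a^*_{{\bf y}_k}
a_{{\bf x}_k}\cdots a_{{\bf x}_1}\big)
-\det\big(\delta_{{\bf x}_i,{\bf y}_l}\,f_t({\bf x}_i)\big)_{i,l\le k}\Big|
\le KN^{-1/2}
\]
for all $N\ge1$, all $0\le t\le\tau_*N$, and all cells ${\bf x}_i,{\bf y}_l$.
\end{thm}

In particular, (\ref{eq:Broadwell}) follows from (\ref{eq:U}) and (\ref{eq:V})
with no auxiliary modes. The rate $N^{-1/2}$ is optimal. Indeed, in that example
the expectation of $a_1^*a_2^*a_3a_4$ at $t=1$ is of order $\lambda$ wherever
$Q\ne0$, while it vanishes in the limiting state. The cases $k=1,2$ give a law of
large numbers for macroscopic densities. We do not know whether the auxiliary
modes can be removed when different rules share a species.

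\medskip

As in \cite{BJPSS}, the proof passes through an auxiliary dynamics. In ours, every
collision carries an independent random sign. After averaging over the signs the
evolution is Markovian, and its kinetic limit is easy to obtain. The true dynamics
corresponds to one particular choice of the signs, and we reach it through the
Fourier--Walsh expansion in these variables. There are three steps.
\begin{enumerate}
\item In mean square, the expansion has exponential tails at every kinetic time.
\item By (A), two terms interfere only if they differ by an {\it even set} of
collisions. Even sets of size $O(\sqrt N)$ are rare, so the tail bounds carry over
to the true signs up to that order.
\item The error made by truncating at order $b\sqrt N$ is amplified at most by
$\exp(c\sqrt N)$, with $c$ independent of $b$. For large $b$ the tails win.
\end{enumerate}
Combining a high-order expansion with a stability estimate is the scheme of
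\cite{DH1}. Truncated orthogonal expansions are familiar from random circuits
\cite{AGLLV}. Step 1 is a mean-square version of the Lieb--Robinson bound
\cite{LR}. In Step 2 we count by two-colored cycles, as in the theory of tensor
models \cite{Gu}, and Lemma \ref{lem:rigid} is modeled on the lower bound theorem
for balanced complexes \cite{GKN}.

\medskip

Section \ref{sec:exp} sets up the expansion. Section \ref{sec:growth} compares the
true and the auxiliary dynamics. The two theorems are proved in Section
\ref{sec:proof}. Appendix \ref{app:kin} treats the kinetic equation, and Appendix
\ref{app:count} contains the counting of even sets.

\section{The expansion in the collision signs}\label{sec:exp}

We fix $\tau_*$, $p$ and $t\le\tau_*N$, and write $\omega=\omega_N$. Constants $C$
may depend on the model, on $\tau_*$ and $p$, and on the Lipschitz constant of the
data. They do not depend on $N$, on $t$, or on the position of the cells. The left
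side of (\ref{eq:main}) is at most $2\|A\|$, so we may assume that $N$ is large.

\medskip

{\it Lines and gates.} We work in the interaction picture. The cell $(x,j)$ is
identified with the space-time {\it line} $\{(t',x+t'v_j):t'\in\bZ\}$ of species
$j$. The automorphism $\mathsf S^{t'}G_I\mathsf S^{-t'}$ is a product of {\it gates}
$g_z$, indexed by $z=(t',x,I)$. The gate $g_z$ acts on the four lines of species
$j\in I$ through $(t',x)$, and we also write $z$ for this set of four lines. Two
lines belong to at most $|\cR|$ common gates.

Gates with the same $(t',I)$ act on disjoint lines and form a {\it layer}. Let
$G_1,\dots,G_T$ be the layers in chronological order, with $T=|\cR|t$. Then
\[
\omega_{N,t}(A)=\omega(G_1\cdots G_T\,\mathsf S^tA).
\]
From now on we write $A$ for $\mathsf S^tA$, which is an operator on $p$ lines.

Only the gates in the backward light cones of the $p$ cells matter. We call this
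set $\Lambda$ and delete all other gates. Then $|\Lambda|\le CN^4$, and only
finitely many lines are involved. We number the gates $z_1,\dots,z_{|\Lambda|}$ so
that earlier layers come first.

A {\it letter} is a product of distinct Majorana operators $a+a^*$, $i(a-a^*)$ of
one line; the empty product is allowed. Letters are unitary. An operator $Y$ on
$q$ lines is a linear combination of products of $q$ letters, with coefficients
whose moduli sum to at most $4^{mq}\|Y\|$. We may therefore assume that $A$ is a
product of $p$ letters.

\medskip

{\it Signs.} For $s=(s_z)\in\{\pm1\}^\Lambda$, let $g_z^s$ be the gate with $V_I$
replaced by $s_zV_I$. Let $\alpha_r^s=G_1^s\cdots G_r^s$ be the resulting evolution
through $r$ layers. The true dynamics $\alpha_r^+$ is obtained when all signs are
$+1$. We write $\bE$ for the uniform average over $s$. Separating the parts even
and odd in $\lambda$, we get
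\begin{equation}\label{eq:DJ}
g_z^s=\sD_z+s_z\sJ_z,\qquad \sD_z=1+\lambda^2\cL_I+O(\lambda^4),\qquad
\sJ_z=O(\lambda).
\end{equation}
The map $\sD_z$ is an average of two automorphisms. Every operator-valued function
of the signs has an expansion
\[
X(s)=\sum_{\Gamma\subset\Lambda}\wh X(\Gamma)\prod_{z\in\Gamma}s_z .
\]
We use the notation
\[
\partial_SX=\sum_{\Gamma\supset S}\wh X(\Gamma)\prod_{z\in\Gamma\setminus S}s_z,
\qquad \|Y\|_\omega=\omega(Y^*Y)^{1/2}.
\]
Left multiplication by a unitary preserves $\|\cdot\|_\omega$.

\medskip

{\it Words.} A word of length $k\ge0$ is a function
\begin{equation}\label{eq:word}
X(s)=\alpha_{r_k}^s(B_k)\cdots\alpha_{r_1}^s(B_1),\qquad
0\le r_k\le\dots\le r_1\le T,
\end{equation}
where the $B_i$ are letters. Because the times are ordered, $X$ is obtained from
the operator $1$ by applying each gate exactly once, from the last to the first,
and multiplying from the left by letters between layers. Hence $\partial_SX$ is
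obtained by using $\sJ_z$ instead of $g_z^s$ for $z\in S$. Likewise,
$\wh X(\Gamma)$ is obtained by using $\sJ_z$ for $z\in\Gamma$ and $\sD_z$ for
$z\notin\Gamma$.

We call a set $\cC\subset\Lambda$ {\it even} if, for every rule $I$ and every line
$\ell$, it contains an even number of gates of type $I$ acting on $\ell$.

\begin{lem}\label{lem:sel}
Let $X$ be a word, and suppose that the symmetric difference
$\Gamma\triangle\Gamma'$ is not even. Then
$\omega(\wh X(\Gamma)^*\wh X(\Gamma'))=0$, and at least one of
$\omega(\wh X(\Gamma))$, $\omega(\wh X(\Gamma'))$ vanishes.
\end{lem}

\begin{proof}
Choose $I$ and a line $\ell$, of species $j$, for which evenness fails. Let
$\theta$ be $\theta_{j,I}$ acting on $\ell$ alone. By (A), $\theta$ commutes with
all $\sD_z$. It anticommutes with $\sJ_z$ if $z$ has type $I$ and contains $\ell$,
and commutes with $\sJ_z$ otherwise. Letters are eigenvectors of $\theta$ with
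eigenvalue $\pm1$. Hence $\wh X(\Gamma)$ and $\wh X(\Gamma')$ have opposite parity
under $\theta$. Since $\omega\circ\theta=\omega$, both claims follow.
\end{proof}

The next proposition contains all the geometry that we need. It is proved in
Appendix \ref{app:count}.

\begin{prp}\label{prp:count}
For every $a\ge1$ there are $C_a$ and $N_a$ such that, for $N\ge N_a$ and every
$z\in\Lambda$,
\[
\sum_{\substack{\cC\ {\rm even}\\ |\cC|\le a\sqrt N}}(a\lambda)^{|\cC|}\le C_a,
\qquad
\sum_{\substack{\cC\ {\rm even},\ z\in\cC\\ |\cC|\le a\sqrt N}}
(a\lambda)^{|\cC|}\le C_aN^{-4}.
\]
\end{prp}

The power $N^{-4}$ comes from the vertex sets of parallelepipeds spanned by the
four directions of a rule. These have $16$ points and four free side lengths.

\section{Bounds on the growth of correlations}\label{sec:growth}

In this section we show that the true dynamics is close to the average over the
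signs.

\begin{thm}\label{thm:compare}
Under the assumptions of Theorem \ref{thm:main}, if $A$ is a product of $p$
letters, then
\[
\big|\omega(\alpha_T^+(A))-\bE\,\omega(\alpha_T^s(A))\big|\le C\lambda .
\]
\end{thm}

We begin with estimates for a single gate. Let $E_\ell$ be the linear map that
annihilates the Majorana monomials involving the line $\ell$ and fixes all others.
This is the trace-preserving conditional expectation onto the algebra of the other
lines \cite{AM}. In particular it is unital and completely positive, and it
commutes with multiplication by operators of the other lines. The maps $E_\ell$
commute with each other. For a set $L$ of lines we put
\[
\delta_L=\prod_{\ell\in L}(1-E_\ell).
\]
The size of $\delta_LX$ measures how much $X$ depends on all the lines of $L$
jointly. We use the norm
\[
\tn X=\|\bE\,X^*X\|^{1/2}
=\Big\|\sum_\Gamma\wh X(\Gamma)^*\wh X(\Gamma)\Big\|^{1/2}.
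\]
It equals $\|X\|$ if $X$ does not depend on $s$.

\begin{lem}\label{lem:gate}
Let $X$ be independent of $s_z$, let $L$ be a set of lines, and put
$\sigma=\sum_{\ell\in z}\tn{\delta_{(L\setminus z)\cup\{\ell\}}X}$. Then, with $C$
depending only on the model,
\begin{equation}\label{eq:g1}
\tn{\delta_L(\sD_z-1)X}\le C\lambda^2\sigma,\qquad
\tn{\delta_L\sJ_zX}\le C\lambda\sigma .
\end{equation}
If $L\cap z=\emptyset$, then $\tn{\delta_Lg_z^sX}$ and $\tn{\delta_L\sD_zX}$ are at
most $\tn{\delta_LX}$. If $L\cap z\neq\emptyset$, then
\begin{equation}\label{eq:g2}
\tn{\delta_Lg_z^sX}^2\le\tn{\delta_LX}^2+C\lambda^2\sigma^2 .
\end{equation}
\end{lem}

\begin{proof}
By the Kadison--Schwarz inequality, $E_\ell$ and $\sD_z$ are contractions for
$\tn\cdot$. For constant operators $B,B'$ we have $\tn{BXB'}\le\|B\|\|B'\|\tn X$.
Expanding the gate in commutators, we see that $\sD_z-1$ and $\sJ_z$ have norms at
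most $C\lambda^2$ and $C\lambda$ with respect to $\tn\cdot$.

The gate commutes with $E_\ell$ for $\ell\notin z$. Put $Y=\delta_{L\setminus z}X$
and $E_z=\prod_{\ell\in z}E_\ell$. The unitary implementing the gate is even, so it
commutes with all operators on the lines outside $z$. Therefore
$(\sD_z-1)E_z=\sJ_zE_z=0$. Telescoping the product gives
$\tn{(1-E_z)Y}\le\sigma$. Since $\delta_{L\cap z}$ has norm at most $16$, we obtain
(\ref{eq:g1}).

If $L\cap z=\emptyset$, then $\bE\,(g_z^sY)^*(g_z^sY)=\sD_z(\bE\,Y^*Y)$. This gives
the second claim. In general, the cross terms in $s_z$ average to zero, so that
\[
\tn{\delta_Lg_z^sX}^2\le\tn{\delta_L\sD_zX}^2+\tn{\delta_L\sJ_zX}^2 .
\]
If $L\cap z\ne\emptyset$, then $\tn{\delta_LX}\le8\sigma$, and (\ref{eq:g2})
follows from (\ref{eq:g1}).
\end{proof}

\subsection{The auxiliary dynamics}

The next proposition gives exponential tails for the expansion of a word. There is
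no smallness condition on $\tau_*$, which affects only the constants.

\begin{prp}\label{prp:tail}
There are $u\in(0,1]$ and $C_0$, depending only on the model and on $\tau_*$, such
that for every word $X$ of length $k$ and every $S\subset\Lambda$,
\begin{equation}\label{eq:tail}
\sum_{\Gamma\supset S}(1+u)^{|\Gamma|}\,\|\wh X(\Gamma)\|_\omega^2
\le5^k(C_0\lambda)^{2|S|}.
\end{equation}
For the word $X=\alpha_T^s(A)$ there are, moreover, numbers $h(z)\ge0$ with
$\sum_zh(z)^2\le C$ such that the following holds. If $S\ne\emptyset$ and $z$ is
the last gate of $S$, then the left side of (\ref{eq:tail}) is at most
$h(z)^2(C_0\lambda)^{2|S|-2}$.
\end{prp}

\begin{proof}
Let $C_1$ be a constant to be fixed below, and put
\[
u=e^{-C_1|\cR|\tau_*},\qquad y_r=u(1+C_1\lambda^2)^r .
\]
Then $u\le y_r\le1$ for $0\le r\le T$. Given a weight $y(\ell)\in[u,1]$ for each
line, let $y^L=\prod_{\ell\in L}y(\ell)$ and
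\[
\cE_y(X)=\sum_{S\subset\Lambda}\sum_Lu^{|S|}\,y^L\,\tn{\delta_L\partial_SX}^2 .
\]
Keeping only $L=\emptyset$, and bounding the operator norm from below by the
expectation in $\omega$, we find
\begin{equation}\label{eq:Elow}
\cE_y(X)\ge\sum_\Gamma(1+u)^{|\Gamma|}\|\wh X(\Gamma)\|_\omega^2 .
\end{equation}

We build the word from the inside out. We start from the operator $1$, with all
weights equal to $y_T$; then $\cE_y(1)=1$. When a gate of layer $r$ is applied, we
lower the weights of its four lines from $y_r$ to $y_{r-1}$. When the layer is
complete, we lower the remaining weights as well, which can only decrease $\cE_y$.

Suppose first that we multiply by a letter $B$ on the line $\ell$. If
$\ell\notin L$, then $\delta_L(BY)=B\delta_LY$. If $\ell\in L$, then
$\tn{\delta_L(BY)}\le2\tn{\delta_{L\setminus\{\ell\}}Y}$. Hence
\begin{equation}\label{eq:letter}
\cE_y(BX)\le5\,\cE_y(X).
\end{equation}

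Suppose next that we apply a gate $z$ of layer $r$ to an operator $X$, which is
necessarily independent of $s_z$. Let $y$ and $y'$ be the weights before and after
this step, and put
\[
\cI=\sum_S\ \sum_{L\cap z=\emptyset}\ \sum_{\ell\in z}u^{|S|}y^L\,
\tn{\delta_{L\cup\{\ell\}}\partial_SX}^2\ \le\ u^{-1}\cE_y(X).
\]
Looking at the sets $L$ that contain exactly one line of $z$, we see that
\[
\cE_{y'}(X)\le\cE_y(X)-C_1\lambda^2y_{r-1}\,\cI .
\]
For $z\notin S$ we have $\partial_Sg_z^sX=g_z^s\partial_SX$ and
$\partial_{S\cup\{z\}}g_z^sX=\sJ_z\partial_SX$. We apply Lemma \ref{lem:gate} to
$\partial_SX$. An error term arises only if $L$ contains a line of $z$, or if the
derivative $\partial_z$ is present. In the first case it carries a factor
$y_{r-1}$, and in the second a factor $u\le y_{r-1}$. Therefore
\[
\cE_{y'}(g_z^sX)\le\cE_{y'}(X)+C'\lambda^2y_{r-1}\,\cI,
\]
where $C'$ depends only on the model. We choose $C_1=C'+1$. Using (\ref{eq:g1})
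once more, we arrive at
\begin{equation}\label{eq:step}
\cE_{y'}(g_z^sX)\le\cE_y(X)-\lambda^2u\,\cI,\qquad
\cE_{y'}(\sJ_zX)\le C\lambda^2\cI\le Cu^{-1}\lambda^2\cE_y(X).
\end{equation}

For a word $X$ of length $k$, (\ref{eq:letter}) and (\ref{eq:step}) give
$\cE_y(\partial_SX)\le5^k(Cu^{-1}\lambda^2)^{|S|}$. By (\ref{eq:Elow}), the left
side of (\ref{eq:tail}) is at most $2^{|S|}\cE_y(\partial_SX)$. This proves
(\ref{eq:tail}).

For the last claim, let $X_z$ be obtained from $A$ by applying all gates that come
after $z$, and set $h(z)^2=2\cE_{y'}(\sJ_zX_z)$. Estimating the remaining gates as
before gives the stated bound. By (\ref{eq:step}),
\[
h(z)^2\le Cu^{-1}\big(\cE_y(X_z)-\cE_{y'}(g_z^sX_z)\big).
\]
The differences on the right sum to at most the initial value $\cE_y(A)\le5^p$.
\end{proof}

\subsection{Comparison of true and truncated dynamics}

Let $b\ge1$ be a constant to be chosen below, and let $n=\lceil b\sqrt N\rceil$. We
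define
\[
[X]=\sum_{|\Gamma|\le n}\wh X(\Gamma).
\]
This is the truncated expansion of $X$, evaluated at the true signs. We first
transfer the tail bound to such sums.

\begin{lem}\label{lem:transfer}
Let $X$ be a word of length $k$, and let $\cS$ be any family of sets $\Gamma$ with
$|\Gamma|\in\{n,n+1\}$. Then, for $N$ large depending on $b$,
\[
\Big\|\sum_{\Gamma\in\cS}\wh X(\Gamma)\Big\|_\omega\le C_b\,5^{k/2}(1+u)^{-n/2}.
\]
\end{lem}

\begin{proof}
Fix a set $\cC$, and consider the pairs with $\Gamma\triangle\Gamma'=\cC$. If
$\Gamma\cap\cC=S$, then $\Gamma'\supset\cC\setminus S$. We sum over the
$2^{|\cC|}$ choices of $S$, and use the Cauchy--Schwarz inequality together with
(\ref{eq:tail}). This gives
\begin{equation}\label{eq:pair}
\sum_{\Gamma\triangle\Gamma'=\cC}(1+u)^{(|\Gamma|+|\Gamma'|)/2}\,
\|\wh X(\Gamma)\|_\omega\|\wh X(\Gamma')\|_\omega\le5^k(2C_0\lambda)^{|\cC|}.
\end{equation}
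Now expand the square of the norm in the statement. By Lemma \ref{lem:sel}, only
even sets $\cC$ contribute, and they satisfy $|\cC|\le2n+2$. The claim follows from
(\ref{eq:pair}) and Proposition \ref{prp:count}.
\end{proof}

We can now control the truncation error. In the proof the true fields, about which
we know nothing yet, appear only as factors on the left, where their unitarity is
enough.

\begin{prp}\label{prp:stab}
If $b$ is large enough, depending only on the model and on $\tau_*$, then
\[
\big\|\alpha_T^+(A)-[\alpha_T^s(A)]\big\|_\omega\le CNe^{-\sqrt N}.
\]
\end{prp}

\begin{proof}
Let $X$ be a word of length $k$ whose times in (\ref{eq:word}) are all at least
$r$. For an operator $Y$ independent of $s$, put
\[
\Delta_r(Y,X)=\alpha_r^+(Y)\,[X]-[\alpha_r^s(Y)X].
\]
Let $e(r)$ be the supremum of $5^{-k/2}\|\Delta_r(B,X)\|_\omega$ over all letters
$B$, all $k\ge0$, and all such words $X$. Clearly $e(0)=0$. For letters
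$B_1,\dots,B_q$ we have the telescoping identity
\[
\Delta_r(B_q\cdots B_1,X)=\sum_{i=1}^q\alpha_r^+(B_q\cdots B_{i+1})\,
\Delta_r\big(B_i,\ \alpha_r^s(B_{i-1}\cdots B_1)X\big).
\]
The last argument is again a word with times at least $r$. Hence
\begin{equation}\label{eq:tele}
\|\Delta_r(B_q\cdots B_1,X)\|_\omega\le q\,5^{(k+q)/2}\,e(r).
\end{equation}

Let $r\ge1$ and let $B$ be a letter. If no gate of layer $r$ acts on its line, then
$\Delta_r(B,X)=\Delta_{r-1}(B,X)$. Otherwise, let $z$ be that gate and put
\[
B'=(\sD_z-1)B,\qquad B''=\sJ_zB,\qquad Z=\alpha_{r-1}^s(B'')X .
\]
Since $\alpha_r^s(B)=\alpha_{r-1}^s(B+B'+s_zB'')$, we obtain
\begin{equation}\label{eq:rec}
\Delta_r(B,X)=\Delta_{r-1}(B,X)+\Delta_{r-1}(B'+B'',X)+[Z]-[s_zZ].
\end{equation}
Both $B'$ and $B''$ are combinations of products of four letters, with coefficients
whose moduli sum to at most $C\lambda$. The second term in (\ref{eq:rec}) is
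therefore controlled by (\ref{eq:tele}). The last two terms cancel except at the
boundary of the truncation:
\[
[Z]-[s_zZ]=\sum_{|\Gamma|=n,\ z\notin\Gamma}\wh Z(\Gamma)
-\sum_{|\Gamma|=n+1,\ z\in\Gamma}\wh Z(\Gamma).
\]
Since $Z$ is a combination of words of length $k+4$, Lemma \ref{lem:transfer}
applies. We conclude that
\[
e(r)\le(1+C_2\lambda)\,e(r-1)+C_b(1+u)^{-n/2},
\]
where $C_2$ depends only on the model, and in particular not on $b$. Hence
\[
e(T)\le C_b\,T\,e^{C_2|\cR|\tau_*\sqrt N}\,(1+u)^{-b\sqrt N/2}.
\]
We fix $b$ so that $(1+u)^{b/2}\ge e^{C_2|\cR|\tau_*+1}$. The claim follows from
(\ref{eq:tele}) with $r=T$, $q=p$ and $X=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compare}}

Let $X=\alpha_T^s(A)$ and $\phi_\Gamma=\omega(\wh X(\Gamma))$, so that
$\phi_\emptyset=\bE\,\omega(X)$. By Proposition \ref{prp:stab}, it suffices to show
that
\[
\Phi=\sum_{0<|\Gamma|\le n}|\phi_\Gamma|\le C\lambda .
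\]
By Lemma \ref{lem:sel}, any two sets with $\phi_\Gamma\neq0$ differ by an even set.
Therefore
\[
\Phi^2\le\sum_{0<|\Gamma|\le n}|\phi_\Gamma|^2
+\sum_{\substack{\cC\ {\rm even}\\ 0<|\cC|\le2n}}\ \
\sum_{\Gamma\triangle\Gamma'=\cC}\|\wh X(\Gamma)\|_\omega\|\wh X(\Gamma')\|_\omega .
\]
For $\Gamma\ne\emptyset$, (\ref{eq:tail}) with $|S|=1$ gives
$|\phi_\Gamma|\le C\lambda$. So the first sum is at most $C\lambda\Phi$.

In the second sum we argue as in (\ref{eq:pair}). Let $z$ be the last gate of
$\cC$. It is also the last gate of whichever of $S$ and $\cC\setminus S$ contains
it. For that set we use the second part of Proposition \ref{prp:tail}. The inner
sum is then at most $C\lambda^{-1}h(z)(2C_0\lambda)^{|\cC|}$. By Proposition
\ref{prp:count}, the total is at most
\[
C\lambda^{-1}N^{-4}\sum_{z\in\Lambda}h(z)
\le C\lambda^{-1}N^{-4}|\Lambda|^{1/2}\le C\lambda^3 .
\]
Thus $\Phi^2\le C\lambda\Phi+C\lambda^3$, and $\Phi\le C\lambda$. \qed

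\section{Proof of main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:compare}, it remains to compute
\[
\bE\,\omega(\alpha_T^s(A))=\omega(A_0),\qquad\text{where}\quad
A_q=\sD_{z_{q+1}}\cdots\sD_{z_{|\Lambda|}}A .
\]
We define product states recursively. Let $\nu_0=\omega$, and let $\nu_q$ be the
product of the one-line marginals of $\nu_{q-1}\circ\sD_{z_q}$. These marginals are
even states. With $\mu_q=\nu_{q-1}\circ\sD_{z_q}-\nu_q$, we have
\[
\omega(A_0)-\nu_{|\Lambda|}(A)=\sum_q\mu_q(A_q).
\]
By (\ref{eq:DJ}), $\|\mu_q\|\le C\lambda^2$. Moreover $\mu_q$ vanishes on operators
that involve at most one line of $z_q$, because its two terms have the same
one-line marginals and both factorize between $z_q$ and its complement. Inserting
$1=\prod_{\ell\in z_q}(E_\ell+\delta_{\{\ell\}})$, we find
\begin{equation}\label{eq:chaos}
|\mu_q(A_q)|\le C\lambda^2\sum_{L\subset z_q,\ |L|=2}\|\delta_LA_q\| .
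\end{equation}

To sum these errors, we define numbers $\beta_q(L)$ for $|L|\in\{1,2\}$ by
$\beta_{|\Lambda|}(L)=\|\delta_LA\|$ and
\[
\beta_{q-1}(L)=\beta_q(L)+C\lambda^2\,{\bf 1}_{L\cap z_q\ne\emptyset}
\sum_{\ell\in z_q}\beta_q\big((L\setminus z_q)\cup\{\ell\}\big).
\]
Lemma \ref{lem:gate} shows that $\|\delta_LA_q\|\le\beta_q(L)\le\beta_0(L)$. The
sum $\sum_L\beta_q(L)$ is at most $C$ for $q=|\Lambda|$. Each $L$ meets at most two
gates of a layer, so the increase of this sum across one layer is at most
$C\lambda^2$ times its new value. There are $T\le C\lambda^{-2}$ layers, and
therefore $\sum_L\beta_0(L)\le C$. Since a pair of lines lies in at most $|\cR|$
gates, (\ref{eq:chaos}) gives
\begin{equation}\label{eq:chaos2}
|\omega(A_0)-\nu_{|\Lambda|}(A)|\le C\lambda^2 .
\end{equation}

Now run the same recursion with all the gates of the lattice. Let $\sigma_j(t,x)$
be the marginal, after $t$ time steps, on the line of species $j$ through $(t,x)$.
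It depends only on the gates in the backward light cone of $(t,x)$. Hence the
marginals of $\nu_{|\Lambda|}$ on the lines of $A$ are given by $\sigma$. The
$\sigma_j(t,x)$ are even states, $\sigma_j(0,x)=\rho_j^0(x/N)$, and (\ref{eq:DJ})
implies
\begin{equation}\label{eq:scheme}
\sigma_j(t,x)=\sigma_j(t-1,x-v_j)
+N^{-1}\cQ_j\big((\sigma_i(t-1,x-v_i))_i\big)+O(N^{-2}).
\end{equation}
By Lemma \ref{lem:kin}, $\|\sigma_j(t,x)-\rho_j(t/N,x/N)\|\le C/N$. Together with
(\ref{eq:chaos2}) and Theorem \ref{thm:compare}, this proves (\ref{eq:main}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:UU}]
If there is one rule, (A) holds with the parity of $a_j$. If there are several, it
holds with $\theta_{j,I}$ changing the sign of $c_{j,I}$ only. In both cases the
initial states have the required invariance, so Theorem \ref{thm:main} applies.

The operator $M_I$ is self-adjoint, satisfies $M_I^2=1$, and commutes with the
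physical modes. It therefore drops out of $\cL_I(a_j^*a_j)$. Let $P_I$ project onto
the configuration in which $j_1,j_2$ are occupied and $j_3,j_4$ are empty, and let
$P_I'$ project onto the opposite configuration. The operator
$a_{j_1}^*a_{j_2}^*a_{j_3}a_{j_4}+\text{h.c.}$ exchanges these two configurations,
up to a sign, and annihilates all others. Hence
\[
\cL_I(a_j^*a_j)=\epsilon_{j,I}\,q_I\,(P_I'-P_I).
\]
It follows that $f_j=\rho_j(a^*a)$ solves (\ref{eq:DVM}). On the physical modes,
the product state in (\ref{eq:main}) is the quasi-free state with density $f_t$.
The claim follows from (\ref{eq:main}) with $p=2k$ and from Wick's rule.
\end{proof}

\appendix

\section{Existence of the kinetic evolution}\label{app:kin}

\begin{lem}\label{lem:kin}
Let the $\rho_j^0$ be Lipschitz functions with values in the even states. Then the
integrated form of (\ref{eq:kin}) has a unique global bounded continuous solution,
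and its values are even states. The solution of (\ref{eq:scheme}) satisfies
$\|\sigma_j(t,x)-\rho_j(t/N,x/N)\|\le C/N$ for $t\le\tau_*N$.
\end{lem}

\begin{proof}
The map $\cQ$ is a polynomial on the finite-dimensional space of families of even
functionals. By a contraction argument, the equation
\[
\rho_j(\tau,\xi)=\rho_j^0(\xi-\tau v_j)
+\int_0^\tau\cQ_j\big(\rho(\tau',\xi-(\tau-\tau')v_j)\big)\,d\tau'
\]
has a unique local bounded continuous solution, which extends as long as it stays
bounded. Consider a closed time interval on which it is bounded. Gronwall's
inequality, applied to translates, shows that $\rho$ is Lipschitz in $\xi$. By the
equation it is then Lipschitz in $\tau$ as well. Consequently $\rho_j(t/N,x/N)$
satisfies (\ref{eq:scheme}), with a different remainder of order $N^{-2}$. The
discrete Gronwall inequality gives the bound $C/N$ on this interval.

The $\sigma_j(t,x)$ are states, and the points $(t/N,x/N)$ become dense as
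$N\to\infty$. Hence $\rho$ takes values in the states. This a priori bound makes
the solution global.
\end{proof}

\section{Counting of even sets}\label{app:count}

In this appendix we prove Proposition \ref{prp:count}. A {\it circuit} is a minimal
non-empty even set. Every even set is a disjoint union of circuits, and all gates
of a circuit have the same type. So we fix a rule, and regard its gates as points
of $\bZ^{1+d}$. The four lines through a point have the directions $w_i=(1,v_i)$,
which we label by $i=1,\dots,4$. Any three of these vectors are linearly
independent. We will show that, for $a\ge\max(1,\tau_*)$ and large $N$,
\begin{equation}\label{eq:circ}
\sum_{\substack{\cC\ {\rm circuit},\ z\in\cC\\ |\cC|\le a\sqrt N}}
(a\lambda)^{|\cC|}\le CN^{-4}.
\end{equation}
Throughout the appendix, constants may depend on $a$. Given (\ref{eq:circ}), the
first sum in Proposition \ref{prp:count} is at most $\exp(C|\Lambda|N^{-4})\le C$.
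The second is at most the first times (\ref{eq:circ}).

\medskip

{\it Patterns.} Label the points of a circuit by $1,\dots,k$, giving $z$ the label
$1$, and pair up the points on each line. This yields four perfect matchings
$\pi_1,\dots,\pi_4$ of $\{1,\dots,k\}$. We call them a {\it pattern} of the
circuit. In particular, $k$ is even. By minimality, the graph formed by the four
matchings is connected.

Let $U$ be the real vector space of maps $\zeta:\{1,\dots,k\}\to\bR^{1+d}$ such
that
\[
\zeta(q)-\zeta(\pi_iq)\in\bR w_i\qquad\text{for all }q\text{ and }i,
\]
and let $\kappa$ be the dimension of $U$ modulo constant maps. Given $\zeta(1)$, an
element of $U$ is determined by the time differences along the edges of the graph,
and hence by $\kappa$ of them. So a pattern belongs to at most $(3aN)^\kappa$
labeled circuits through $z$.

Let $P(k,\kappa)$ be the number of patterns that occur with given $k$ and $\kappa$,
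divided by $(k-1)!$. Then the left side of (\ref{eq:circ}) is at most
\begin{equation}\label{eq:sum}
\sum_{k\le a\sqrt N}\ \sum_\kappa\,(a\lambda)^k\,(3aN)^\kappa\,P(k,\kappa).
\end{equation}
The union of $\pi_i$ and $\pi_j$ is a collection of cycles. Let $F_{ij}$ be their
number, and put $F_i=\sum_{j\ne i}F_{ij}$. A pattern with many free parameters must
have many such cycles.

\begin{lem}\label{lem:rigid}
Every pattern of a circuit satisfies
\[
\max_iF_i\ge\tfrac94\kappa+3,\qquad \kappa\le\tfrac13(k-4),\qquad k\ge14 .
\]
\end{lem}

The proof rests on an incidence estimate. Let $w_1,\dots,w_4\in\bR^3$, any three of
them independent, and let $\cC\subset\bR^3$ be a circuit for these directions. Let
$\mathcal P$ be the set of lines of direction $w_1$ that meet $\cC$. Each of them
lies in exactly one plane parallel to $w_1$ and $w_j$, for $j=2,3,4$. We refer to
these as the planes of family $j$. For $J\subset\mathcal P$, let $e(J)$ be the
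number of such planes that contain a line of $J$. Let $r(J)$ be the real rank of
the incidence matrix between the lines of $J$ and the planes. We also fix linear
forms $\varphi_j$ with kernel ${\rm span}(w_1,w_j)$, normalized so that
$\varphi_2+\varphi_3+\varphi_4=0$.

\begin{lem}\label{lem:inc}
We have $r(\mathcal P)\ge\frac23e(\mathcal P)-1$.
\end{lem}

\begin{proof}
For $c:\mathcal P\to\bR$ and a plane $\Pi$, put
$\partial c(\Pi)=\sum_{\ell\subset\Pi}c(\ell)$.

{\it Step 1: if $\partial c\neq0$, then its support contains at least three
planes.} The sum of $\partial c$ over each of the three families equals
$\sum_\ell c(\ell)$. Suppose that the support has at most two planes. Then one
family is missed, so all three sums vanish. The support thus consists of two planes
$\Pi\ne\Pi'$ of one family $j$, with opposite values. The relation among the
$\varphi_i$ gives
\[
\sum_i\ \sum_{\Pi''\text{ in family }i}\varphi_i(\Pi'')\,\partial c(\Pi'')=0 .
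\]
Hence $\varphi_j(\Pi)=\varphi_j(\Pi')$, a contradiction.

{\it Step 2: decomposition into tight sets.} Call $J$ tight if
$r(J)\ge\frac23e(J)-1$. A single line is tight. Let
$J\subset\mathcal P'\subset\mathcal P$ be tight, and suppose that
$r(\mathcal P')<r(J)+r(\mathcal P'\setminus J)$. We show that $J$ can be enlarged to
a tight subset of $\mathcal P'$.

Call a plane old if it contains a line of $J$, and new otherwise. Consider the space
of functions $c$, supported in $\mathcal P'\setminus J$, for which $\partial c$
vanishes on all new planes. By the rank assumption, it contains an element with
$\partial c\ne0$. Its elements of minimal support span it, so one of them has
$\partial c\ne0$. Let $R$ be the support of that element, and let $e'$ be the number
of new planes containing a line of $R$.

Each of these new planes contains at least two lines of $R$. By Step 1, at least
three old planes contain one. Hence $3|R|\ge2e'+3$. By minimality, the incidence
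matrix between $R$ and the new planes has rank $|R|-1$. Therefore
\[
r(J\cup R)\ge r(J)+|R|-1\ge r(J)+\tfrac23e',
\]
and $J\cup R$ is tight.

Starting from a single line, we enlarge it until the rank is additive, remove the
resulting set, and repeat. This partitions $\mathcal P$ into tight sets
$J_1,\dots,J_q$ with $r(\mathcal P)=\sum_ir(J_i)$. If $q=1$, we are done.

{\it Step 3: a non-empty proper subset $J\subset\mathcal P$ shares at least three
planes with its complement.} Let $\cC'$ be the set of points of $\cC$ on the lines
of $J$. It is even along $w_1$. For $j=2,3,4$, let $\Sigma_j$ be the set of lines of
direction $w_j$ that meet $\cC'$ in an odd number of points. Since $\cC$ is minimal,
some $\Sigma_j$ is non-empty. Every line of $\Sigma_j$ also contains a point of
$\cC\setminus\cC'$, so it lies in a shared plane of family $j$.

Suppose that at most two planes are shared. Then $\Sigma_l=\emptyset$ for some $l$.
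We regard $\Sigma_j$ as a finite subset of the quotient $\bR^3/\bR w_j$. It is even
along $w_l$, because every plane parallel to $w_j$ and $w_l$ contains an even number
of points of $\cC'$. So $\Sigma_j$ meets at least two lines of direction $w_1$ in
the quotient. Both shared planes therefore belong to family $j$, and the third set
$\Sigma_{l'}$ is empty too.

Thus $\Sigma_j$ lies on two parallel lines and is even along both $w_l$ and
$w_{l'}$. Its part on the second line is then a translate of its part on the first
by two different vectors. This is impossible for a non-empty finite set.

{\it Step 4.} Let $q\ge2$. A plane met by $M\ge2$ of the sets $J_i$ is counted
$M-1\ge M/2$ times too often in $\sum_ie(J_i)$. By Step 3,
$e(\mathcal P)\le\sum_i(e(J_i)-\frac32)$. Hence
$\frac23e(\mathcal P)\le\sum_ir(J_i)=r(\mathcal P)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
We first reduce to $\bR^3$. If the $w_i$ span a three-dimensional space, we
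translate the circuit into that space. Otherwise we apply a generic linear map
$\bR^4\to\bR^3$. It keeps any three directions independent, is injective on the
circuit, and puts no new pairs of points on a common line. So the image is a circuit
with the same pattern. The induced map on $U$ modulo constants is injective, and
hence $\kappa$ does not decrease. We may thus assume that $U$ consists of maps into
$\bR^3$, with $\dim U=\kappa+3$.

Choose $\zeta\in U$ generic, in the following sense: whenever $\zeta(q)-\zeta(q')$
lies in $\{0\}$, in $\bR w_i$ or in ${\rm span}(w_i,w_j)$, the same is true for
every element of $U$. The original circuit is one such element. It follows that
$\zeta$ is injective. It also follows that a set of labels which is even for $\zeta$
is even for the original circuit. So the image of $\zeta$ is a circuit, and we apply
Lemma \ref{lem:inc} to it. Every cycle of $\pi_1\cup\pi_j$ lies in one plane of
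family $j$, and therefore $e(\mathcal P)\le F_1$.

Given $\zeta'\in U$, assign the number $\varphi_j(\zeta'(q))$ to the plane of family
$j$ through $\zeta(q)$. This is well defined by genericity. The three numbers around
any line of $\mathcal P$ sum to zero. Such assignments form a space of dimension
$e(\mathcal P)-r(\mathcal P)\le F_1/3+1$. The assignment vanishes precisely when
$\zeta'$ belongs to the subspace $U_1\subset U$ of maps with values in $\bR w_1$.
The same argument works for each direction, so that
\begin{equation}\label{eq:dimU}
\dim U\le\dim U_i+F_i/3+1,\qquad i=1,\dots,4 .
\end{equation}

An element of $U_i$ has the form $u_iw_i$, where the function $u_i$ is invariant
under $\pi_j$ for all $j\ne i$. The $w_i$ satisfy a single linear relation, and all
its coefficients are non-zero. Hence, if $\sum_iu_iw_i=0$, the $u_i$ are fixed
non-zero multiples of one function. That function is invariant under all four
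matchings, and so it is constant. This shows that $\sum_i\dim U_i\le\dim U+1$.
Summing (\ref{eq:dimU}) over $i$, we obtain $\sum_iF_i\ge9\kappa+12$, which implies
the first claim.

Since $\zeta$ is injective, every cycle has length at least four. Thus
$F_i\le3k/4$, and the second claim follows.

Finally, let $\eta$ be a generic linear form, and consider the point of the circuit
at which it is maximal. Each of the four lines through that point contains further
points of the circuit, all on the side where $\eta$ decreases. So the point
determines the signs of $\eta(w_1),\dots,\eta(w_4)$. The linear relation excludes
exactly two of the $16$ sign vectors. Hence $k\ge14$.
\end{proof}

We now derive two bounds on the number of patterns. The first is effective for large
$\kappa$, and the second for small $\kappa$.

\begin{lem}\label{lem:patterns}
We have $P(k,\kappa)\le C^kk^{k-9\kappa/4}$. If $N$ is large and $k\ge N^{1/3}$, then
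also $P(k,\kappa)\le C^kk^{k-k/18}$.
\end{lem}

\begin{proof}
For a fixed matching $\pi_i$, induction on $k$ gives
\[
\sum_{\pi_j}x^{F_{ij}}=x(x+2)\cdots(x+k-2).
\]
We take $x=k$. There are at most $k^{k/2}$ choices of $\pi_i$, so the number of
patterns with $F_i\ge F$ is at most $k^{k/2}(2k)^{3k/2}k^{-F}$. Dividing by $(k-1)!$
and using Lemma \ref{lem:rigid}, we obtain the first bound.

For the second bound we use that the points of a circuit are distinct. By
connectedness, their coordinates differ by at most $CkN\le Ck^4$. A non-zero integer
of this size has at most $21$ prime factors in the interval $[k^{1/5},2k^{1/5}]$. By
Chebyshev's bound, this interval contains at least $ck^{1/5}/\log k$ primes.
Averaging over them, we find a prime $\wp$ such that at most a fraction $k^{-1/6}$ of
the ordered pairs of points are congruent modulo $\wp$. Let $\mu$ be the empirical
distribution of the circuit in $\bF_\wp^{1+d}$. By Jensen's inequality, its Shannon
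entropy satisfies
\[
H(\mu)\ge-\log\sum_y\mu(y)^2\ge\tfrac16\log k .
\]

Let $\mu_i$ be the image of $\mu$ in the quotient by $w_i$. Since $\wp$ is large, any
three of the $w_i$ remain independent modulo $\wp$ and can be completed to a basis.
We use Shearer's inequality \cite{CGFS}: if every coordinate is retained by at least
two marginals in a family, then the entropies of these marginals sum to at least
twice the total entropy. It gives $H(\mu_i)+H(\mu_j)+H(\mu_l)\ge2H(\mu)$ for each
triple of directions. Therefore $\sum_iH(\mu_i)\ge\frac83H(\mu)$.

We now count. There are at most $k$ choices of $\wp$. Since $\wp^{1+d}\le k$, there
are at most $4^k$ choices of $\mu$. There are at most $e^{kH(\mu)}$ maps
$\{1,\dots,k\}\to\bF_\wp^{1+d}$ with empirical distribution $\mu$. Given such a map,
$\pi_i$ can only pair labels with the same image modulo $w_i$. If these classes have
sizes $n_1,n_2,\dots$, the number of choices of $\pi_i$ is at most
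$\prod_ln_l^{n_l/2}=k^{k/2}e^{-kH(\mu_i)/2}$. The number of patterns is therefore at
most
\[
k\,4^k\,k^{2k}\,\max_\mu e^{-kH(\mu)/3}\le k\,4^k\,k^{2k-k/18}.
\]
Dividing by $(k-1)!$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:count}]
It remains to bound (\ref{eq:sum}) by $CN^{-4}$. We distinguish three ranges of $k$.

For $k\le100$, the number of patterns is bounded. Since $k\ge14$ is even and
$\kappa\le(k-4)/3$ is an integer, we have $\kappa-k/2\le-4$. These terms contribute
at most $CN^{-4}$.

For $100<k\le N^{1/3}$, we use the first bound of Lemma \ref{lem:patterns}, together
with $\kappa\le k/3$ and $N\ge k^{9/4}$. The terms with a given $k$ are at most
\[
C^kN^{-k/2}k^k\big(Nk^{-9/4}\big)^{k/3}
=\big(Ck^{1/4}N^{-1/6}\big)^k\le\big(CN^{-1/12}\big)^k .
\]
Their sum is at most $CN^{-8}$.

For $N^{1/3}<k\le a\sqrt N$, we take the geometric mean of the two bounds of Lemma
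\ref{lem:patterns}, with weights $8/9$ and $1/9$. This gives
$P(k,\kappa)\le C^kk^{k-2\kappa-k/162}$. Since $0\le k-2\kappa\le k$, the terms with a
given $k$ are at most
\[
C^k\sum_\kappa\big(k/\sqrt N\big)^{k-2\kappa}\,k^{-k/162}
\le\big(Ck^{-1/162}\big)^k .
\]
For large $N$ this is at most $2^{-k}$, and the sum over $k>N^{1/3}$ is smaller than
any power of $N^{-1}$. This proves (\ref{eq:circ}).
\end{proof}

\end{document}
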